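\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{Remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Sg}{\Sigma}
\newcommand{\Sb}{\overline{\Sigma}}
\newcommand{\one}{\mathbf 1}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fX}{\mathfrak X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
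\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\sL}{\mathscr L}
\newcommand{\sP}{\mathscr P}
\newcommand{\sR}{\mathscr R}
\newcommand{\N}{\mathrm N}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rec}{rec}

\title[A class number formula and trivial zeros]{A $p$-adic class number formula and trivial zeros of the Katz $p$-adic $L$-functions for CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We evaluate the leading terms of Katz $p$-adic $L$-functions of CM fields at trivial zeros of any order, in terms of complex $L$-values and regulators. For quadratic characters we prove the leading term formula of B\"uy\"ukboduk and Sakamoto, and the $p$-adic Kronecker limit formula proposed by Betina and Hsieh. For a character of any order we prove the product of these formulas over its Galois conjugates. The results hold at every ordinary prime and need no Leopoldt hypothesis. The proof combines a $p$-adic class number formula for extensions of a CM field with derivatives in tamely ramified directions.
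\end{abstract}

\maketitle

\section{Introduction}

\subsection{Conjectures on trivial zeros}
Let $K$ be a CM field of degree $2d$ with maximal totally real subfield $F$, and let $p$ be a prime. We identify $\C$ with $\C_p$ by a fixed isomorphism. Let $\Sg$ be a $p$-ordinary CM type, so that the set $\Sg_p$ of $p$-adic places induced by $\Sg$ is disjoint from its complex conjugate $\Sb_p$. Let $\chi$ be a ray class character of $K$ of conductor prime to $p$, and let $H$ be the field that it cuts out. These are the only standing assumptions.

Katz \cite{Ka} and Hida--Tilouine \cite[Theorem II]{HT} attach to $\chi$ a bounded measure $\cL_\Sg(\chi)$ on the Galois group of the compositum of the $\Z_p$-extensions of $K$. We normalize it as in \cite{BH}, and need only the following part of its interpolation property. There is a ratio of periods $\omega\in\C_p^\times$ with the following property. If a character $\wh\nu$ of this Galois group is the avatar of a Hecke character $\nu$ of infinity type $k\Sg$, with $k\ge4$ and $\nu$ unramified outside $\Sb_p$, then
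\begin{equation}\label{E:Katz}
\wh\nu(\cL_\Sg(\chi))=c_K\,\omega^k\,(k-1)!^{\,d}\,E(\chi\nu)\,L_{\Sb_p}(0,\chi\nu).
\end{equation}
Here $L_S$ is the Hecke $L$-series without the Euler factors at $S$, $D_F$ is the discriminant of $F$, and
\[
c_K=\frac{[\fo_K^\times:\fo_F^\times]}{\sqrt{D_F}},\qquad
E(\lambda)=\prod_{\fP\mid\Sg_p}\bigl(1-\lambda(\fP)^{-1}\N\fP^{-1}\bigr).
\]

Let $\ell_\Sg$ be the continuous homomorphism from the idele class group of $K$ to $\Q_p$ that is unramified outside $\Sg_p$ and equals $\sum_{\sigma\in\Sg}\log_p\sigma$ on the local units at $\Sg_p$. Define $\ell_{\Sb}$ in the same way. Their sum $\ell^{\rm cyc}$ is the logarithm of the cyclotomic character. For $s,t$ near $0$ put
\[
\cL_\Sg(s,t,\chi)=e^{s\ell_\Sg+t\ell_{\Sb}}\bigl(\cL_\Sg(\chi)\bigr),\qquad L_\Sg(s,\chi)=\cL_\Sg(s,s,\chi).
\]
Let $\Sb_p^{\rm irr}$ be the set of $v\in\Sb_p$ with $\chi(v)=1$, and let $\Sb_p^{\rm reg}$ be its complement in $\Sb_p$. Put $r(\chi)=\#\Sb_p^{\rm irr}$ for $\chi\ne\one$, and $r(\one)=\#\Sb_p-1$.

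\begin{conj}[{\cite[Conjecture 1]{BH}}]\label{C1}
$\ord_{s=0}L_\Sg(s,\chi)=r(\chi)$.
\end{conj}

To describe the expected leading term, put $\psi=s\ell_\Sg+t\ell_{\Sb}$. For a $\Sb_p$-unit $u$ of $H$ consider the vectors
\begin{equation}\label{E:lambda}
\lambda_\infty(u)=\bigl((\log|\sigma u|^2)_\sigma,\ (\log|u|_w)_w\bigr),\qquad
\lambda_\psi(u)=\bigl((\log_p\sigma u)_\sigma,\ (\psi_w(u))_w\bigr).
\end{equation}
Here $\sigma$ runs over the embeddings of $H$ above $\Sg$, $w$ runs over the places above $\Sb_p$, and $\psi_w$ is the component of $\psi\circ\N_{H/K}$ at $w$. For $\chi\neq\one$, let $\sR(\chi;s,t)$ be the determinant of $\lambda_\psi\circ\lambda_\infty^{-1}$ on the $\chi$-isotypic part. The case $\chi=\one$ is treated in \S\ref{S:reg}. This determinant is a form of degree $r(\chi)$ in $(s,t)$. Writing $L^*$ for a leading Taylor coefficient, we set
\[
\sP(\chi;s,t)=E(\chi)\,L^*_{\Sb_p}(0,\chi)\,\sR(\chi;s,t).
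\]

\begin{conj}\label{C2}
$\cL_\Sg(s,t,\chi)=c_K\,\sP(\chi;s,t)+(\text{terms of degree}>r(\chi))$.
\end{conj}

This is the leading term formula of B\"uy\"ukboduk and Sakamoto \cite{BS1}, written so that it makes sense without the $\Sg$-Leopoldt conjecture. The lines $s=t$ and $t=0$ give Conjectures 3 and 4 of \cite{BH}; see Remark \ref{R:norm} for the normalization.

For imaginary quadratic $K$ the formula is proved in \cite{BS1} by means of elliptic units, and \cite{CH} studies the derivative by CM congruences. For general $K$, it is deduced in \cite{BS1} from the Rubin--Stark conjecture and further conjectures. Consequences of the main conjecture for the order of vanishing are obtained in \cite{BS2}.

The closest earlier work is that of Betina and Hsieh \cite{BH}. They assume the Leopoldt conjecture for $F$, the $\Sg$-Leopoldt conjecture for $\chi$, and restrictions on $p$ and $\chi$. They show that $L_\Sg(0,\chi)\neq0$ exactly when $r(\chi)=0$. For anticyclotomic $\chi$ they also express the first derivative through the value at $s=0$ of the improved function
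\[
\cL_\Sg^*(s,\chi)=\cL_\Sg(s,0,\chi)\prod_{v\in\Sb_p}\bigl(1-\chi(v)e^{s\ell_\Sg(v)}\bigr)^{-1}.
\]
They prove that this value is non-zero, and leave its evaluation as a conjecture.

\subsection{Statement of the main results}
Write $\chi'\sim\chi$ if $\chi'=\chi^a$ with $a$ prime to the order of $\chi$. Then $r(\chi')=r(\chi)$.

\begin{thmA}\label{TA}
The Taylor series of $\cL_\Sg(s,t,\chi)$ has no terms of degree less than $r(\chi)$. Its part $P(\chi;s,t)$ of degree $r(\chi)$ satisfies
\[
\prod_{\chi'\sim\chi}P(\chi';s,t)=\prod_{\chi'\sim\chi}c_K\,\sP(\chi';s,t).
\]
In particular, Conjecture \ref{C2} holds when $\chi^2=\one$.
\end{thmA}

The theorem has no hypothesis on $p$, on $r(\chi)$ or on any regulator. In the next statement, $\sR_\Sg(\chi)$ and $\sL_\chi$ are the regulator and the cyclotomic $\sL$-invariant of \cite{BH}, recalled in \S\ref{SS:Linv}. The $\Sg$-Leopoldt conjecture for $\chi$ asserts that $\sR_\Sg(\chi)\ne0$.

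\begin{thmA}\label{TB}
Let $\chi\ne\one$. Then $\cL^*_\Sg(s,\chi)$ is analytic at $s=0$. If $\chi$ is quadratic, then
\[
\cL_\Sg^*(0,\chi)=2^{-d}c_K\,E(\chi)\,\sR_\Sg(\chi)\,L^*(0,\chi).
\]
If in addition $\sR_\Sg(\chi)\neq0$, so that $\sL_\chi$ is defined, then
\[
\lim_{s\to0}\frac{L_\Sg(s,\chi)}{s^{r(\chi)}}=\sL_\chi\cdot\cL^*_\Sg(0,\chi)\prod_{v\in\Sb_p^{\rm reg}}(1-\chi(v)).
\]
For $\chi$ of any order, the product of the first identity over all $\chi'\sim\chi$ holds. So does the product of the second, if all the $\sL_{\chi'}$ are defined.
\end{thmA}

Theorem \ref{TA} turns Conjecture \ref{C1} into a question about logarithms of algebraic numbers.

\begin{thmA}\label{TC}
Conjecture \ref{C1} holds for all $\chi'\sim\chi$ if and only if $\sR(\chi';1,1)\ne0$ for all $\chi'\sim\chi$. Moreover:
\begin{enumerate}
\item[(i)] It holds for $\chi$ whenever $H/\Q$ is abelian.
\item[(ii)] It holds for $\chi=\one$ if and only if the Leopoldt conjecture holds for $F$ and the Gross regulator of $K$ is non-zero.
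\item[(iii)] It holds for every $\chi$ if $\Q$-linearly independent $p$-adic logarithms of algebraic numbers are always algebraically independent.
\end{enumerate}
\end{thmA}

A recent claim that the hypothesis in (iii) is true is discussed in \cite{ATG}. We have not examined that claim and do not use it.

\begin{Remark}
We do not prove Conjecture \ref{C2} for an individual character of order greater than $2$. For such characters our results concern the Galois orbit, whereas those of \cite{BH} concern a single character.

The individual formula has a strong archimedean consequence. The form $P(\chi;s,t)$ depends on the isomorphism $\C\simeq\C_p$ only through its restriction to $\overline\Q$. So if $\sR_\Sg(\chi)\ne0$ and the formula holds for every such isomorphism, then $L^*(0,\chi)$ is an algebraic multiple of its Stark regulator. Theorem \ref{TA} is the $p$-adic counterpart of Stark's theorem for rational-valued characters \cite[Ch.~II]{Ta}.
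\end{Remark}

\begin{Remark}\label{R:norm}
In the arXiv version of \cite{BH}, Conjectures 3 and 4 are displayed without the constant $2^{-d}c_K$, and Conjecture 3 carries an extra sign $(-1)^{r(\chi)}$. Theorem \ref{TB} shows that the constant is needed with the normalization \eqref{E:Katz}. Our sign agrees with that of \cite[Theorem 1.2]{BH}.
\end{Remark}

\subsection{The method}
The proof has two steps. The first is a class number formula with trivial zeros (Theorem \ref{T:CNF}) for a finite extension $L$ of $K$. It is an analogue of Colmez's residue formula \cite{Co}, and of Gross's refined class number formula, proved by Hirose \cite{Hi}.

Since $L$ need not be a CM field, Hilbert modular forms are not available. We use instead the equivariant coherent cohomology of a CM abelian scheme, an idea due to Kings and Sprang \cite{KS}. We pass to the tower of isogenies prime to $\Sg_p$, along which the higher coherent cohomology becomes uniquely $p$-divisible. The $p$-adic sigma function of Mazur and Tate \cite{MT} is the model for this in dimension one. We obtain an integral Eisenstein class without any smoothing. Its boundary is the Euler class of the formal group, which turns out to be the $\Sg$-adic regulator. The cocycles of Spie{\ss} \cite{Sp} and Dasgupta--Spie{\ss} \cite{DS} then give both the order of vanishing and the leading term.

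The second step isolates the faithful characters of $\Gal(H/K)$ by dividing the class number formulas of the intermediate fields. If a Leopoldt conjecture fails, this is a division by zero. We therefore add auxiliary primes, in the manner of Kolyvagin, and differentiate in a tamely ramified direction in which all the regulators are non-zero.

Section \ref{S:reg} contains the linear algebra of regulators. The Eisenstein class is built in \S\ref{S:Eis}, and the class number formula is proved in \S\ref{S:CNF}. Theorems \ref{TA} and \ref{TB} are proved in \S\ref{S:aux}, and Theorem \ref{TC} in the Appendix.

\subsection*{Notation and conventions}
A finite set $S$ of finite places of $K$ is \emph{admissible} if it contains $\Sb_p$ and does not meet $\Sg_p$. The letter $L$ denotes a finite extension of $K$ that is unramified above $\Sg_p$, and $n=[L:\Q]/2$. We write $\Sg_L$ for the set of the $n$ embeddings of $L$ above $\Sg$, with a fixed order, and $y^{\Sg}=\prod_{\sigma\in\Sg_L}\sigma(y)$. The places of $L$ above $S$ form the set $S_L=\{w_0,\dots,w_r\}$.

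The groups of $S_L$-units and of roots of unity are $U_{L,S}$ and $\mu_L$, and $h_{L,S}$ is the $S_L$-class number. We put $E_L=\prod_{\fP\mid\Sg_p}(1-\N\fP^{-1})$, the product being over primes of $L$.

Let $\cC_L$ be the group of finite ideles of $L$ modulo $L^\times$. If a homomorphism $\psi$ on $\cC_L$ is unramified at $w$, then $\psi(w)$ is its value on a uniformizer. We put $\chi(v)=0$ if $\chi$ is ramified at $v$. Reciprocity maps are normalized geometrically. The avatar of a Hecke character of infinity type $k\Sg_L$, unramified above $\Sg_p$, equals $y^{k\Sg}$ on the local units above $\Sg_p$. We take $\log_pp=0$.

\section{The regulators and the $\sL$-invariants}\label{S:reg}

\subsection{Regulators of $S$-units}
Let $S$ be admissible, and let $\psi$ be an additive homomorphism on $\cC_L$. For $u_1,\dots,u_{n+r}\in U_{L,S}$ put
\[
\Reg_\psi=\det\bigl(\log_p\sigma u_i\ \big|\ \psi_{w_j}(u_i)\bigr),\qquad
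\Reg_\infty=\det\bigl(\log|\sigma u_i|^2\ \big|\ \log|u_i|_{w_j}\bigr),
\]
with columns indexed by $\sigma\in\Sg_L$ and $1\le j\le r$. A basis of $U_{L,S}$ modulo torsion is \emph{positive} if $\Reg_\infty>0$. We write $\Reg_{L,S}(\psi)$ for $\Reg_\psi$ on a positive basis. Dirichlet's formula $\zeta_{L,S}^*(0)=-h_{L,S}\Reg_\infty/|\mu_L|$ gives
\begin{equation}\label{E:Dir}
-\frac{h_{L,S}}{|\mu_L|}\Reg_{L,S}(\psi)=\zeta^*_{L,S}(0)\,\frac{\Reg_\psi}{\Reg_\infty}.
\end{equation}
For $\C_p$-valued $\psi$, the ratio on the right may be computed on any $n+r$ independent elements.

Let $G=\Gal(H/K)$, and let $Y_S$ be the space of $\C_p$-valued functions on $\Sg_H\sqcup S_H$. Take $\psi=s\ell_\Sg+t\ell_{\Sb}$. The formulas \eqref{E:lambda} define $G$-equivariant maps $\lambda_\infty,\lambda_\psi$ on $\C_p\otimes U_{H,S}$. Adjoin to this space a $G$-invariant vector $\mathbf e$. Let both maps send $\mathbf e$ to the same invariant element of $Y_S$, supported on $S_H$ and with coordinate sum $1$. Then $\lambda_\infty$ is an isomorphism onto $Y_S$. For every character $\xi$ of $G$, including $\one$, define
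\[
\sR_S(\xi,\psi)=\det\bigl(\lambda_\psi\lambda_\infty^{-1}\mid Y_S[\xi]\bigr),\qquad
\sP_S(\xi,\psi)=E(\xi)L_S^*(0,\xi)\sR_S(\xi,\psi).
\]
The sets $S=\Sb_p$ give $\sR(\chi;s,t)$ and $\sP(\chi;s,t)$. Put $r_S(\xi)=\#\{v\in S:\xi_v=1\}$ for $\xi\ne\one$, and $r_S(\one)=\#S-1$.

\begin{lm}\label{L:reg}
\begin{enumerate}
\item[(a)] For $K\subset L\subset H$,
\[
\prod_{\xi\in\wh{\Gal(L/K)}}\sP_S(\xi,\psi)=-\frac{h_{L,S}}{|\mu_L|}E_L\Reg_{L,S}(\psi\circ\N_{L/K}).
\]
\item[(b)] Let $v\notin S\cup\Sg_p$. Then $\sP_{S\cup\{v\}}(\xi,\psi)$ equals $\sP_S(\xi,\psi)$ times $1-\xi(v)$ if $\xi_v\ne1$, and times $-\psi(v)$ if $\xi_v=1$.
\item[(c)] $\ell_\Sg(v)\neq0$ for every finite place $v\notin\Sg_p$.
\end{enumerate}
\end{lm}

\begin{proof}
(a) The linear form $\sum_\sigma y_\sigma+\sum_wy_w$ vanishes on $\lambda_\infty(U_{H,S})$. The form $s\sum_\sigma y_\sigma+\sum_wy_w$ vanishes on $\lambda_\psi(U_{H,S})$, because $\psi\circ\N_{H/K}$ is trivial on $H^\times$. Both forms take the value $1$ on the image of $\mathbf e$. Using them in place of the coordinate $w_0$, we find $\det(\lambda_\psi\lambda_\infty^{-1})=\Reg_\psi/\Reg_\infty$. In particular this does not depend on the image of $\mathbf e$.

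On the $\Gal(H/L)$-invariants, the two maps are those attached to $L$, followed by one and the same rescaling of coordinates. Now use \eqref{E:Dir} and the factorizations of $\zeta_{L,S}$ and $E_L$.

(b) If $\xi_v\neq1$, the $\xi$-parts do not change. If $\xi_v=1$, both matrices become block triangular with one new diagonal entry. The ratio of these entries is $\psi(v)/(-\log\N v)$, and $L^*_S(0,\xi)$ is multiplied by $\log\N v$.

(c) If $\pi$ generates $v^h$ with $h>0$, then $h\ell_\Sg(v)=-\log_p\pi^\Sg$. The $p$-adic unit $\pi^\Sg$ has complex absolute value $\N v^{h/2}>1$, so it is not a root of unity.
\end{proof}

\subsection{The $\sL$-invariant}\label{SS:Linv}
Let $\chi\ne\one$. The regulator $\sR_\Sg(\chi)$ of \cite{BH} is the determinant of $(\log_p\sigma u)_\sigma$ relative to $(\log|\sigma u|)_\sigma$ on the $d$-dimensional $\chi$-part of $\fo_H^\times$. Since $\ell_\Sg$ is unramified at $\Sb_p$, the argument for Lemma \ref{L:reg}(b) gives
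\begin{equation}\label{E:line}
\sP(\chi;s,0)=2^{-d}E(\chi)\sR_\Sg(\chi)L^*(0,\chi)\prod_{v\in\Sb_p^{\rm reg}}(1-\chi(v))\prod_{v\in\Sb_p^{\rm irr}}(-s\ell_\Sg(v)).
\end{equation}

Suppose that $\sR_\Sg(\chi)\ne0$. Then the $\chi$-part of the $\Sb_p$-units is the direct sum of the $\chi$-part of the units and the kernel $\mathbf U_\chi$ of $(\log_p\sigma)_\sigma$. By definition, $(-1)^{r(\chi)}\sL_\chi$ is the determinant of $(\log_p\N_{H_w/\Q_p})_w$ relative to $(\ord_w)_w$ on $\mathbf U_\chi$. Both $\lambda_\infty$ and $\lambda_\psi$ are block triangular for this decomposition, so
\begin{equation}\label{E:diag}
\sP(\chi;1,1)=2^{-d}E(\chi)\sR_\Sg(\chi)L^*(0,\chi)\,\sL_\chi\prod_{v\in\Sb_p^{\rm reg}}(1-\chi(v)).
\end{equation}

\section{An Eisenstein class on CM abelian schemes}\label{S:Eis}

In this section and the next, $\pm$ denotes a sign that comes from homological conventions and depends only on the integers $n$ and $r$. In particular it does not depend on the fields, on $p$, or on the coefficients. The final sign is determined in the proof of Theorem \ref{T:CNF}.

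\subsection{The isogeny tower and its formal group}
Let $R\subset\C_p$ be the ring of integers of a finite extension of the completed maximal unramified extension of $\Q_p$. We take it large enough to contain all $\sigma(\fo_L)$ and the values of $\chi$, and to carry an abelian scheme $A_K$ with $\fo_K$-action such that $A_K(\C)=\C^\Sg/\fo_K$.

Let $J$ be the group of fractional ideals of $L$ prime to $\Sg_p$. For $\fa\in J$ put $A_\fa=\fa\otimes_{\fo_K}A_K$. Then $A_\fa(\C)=\C^{\Sg_L}/\fa$, with coordinates $z_\sigma$. As $\Sg$ is $p$-ordinary, the $\Sg_p$-primary torsion is of multiplicative type and the torsion prime to $\Sg_p$ is \'etale. So the maps $A_\fa\to A_\fb$ for $\fa\subset\fb$ are \'etale, and all the $A_\fa$ have the same formal group $\wh A$, a formal torus.

Put $\Lambda=\prod_{\fP\mid\Sg_p}\fo_{L,\fP}$ and $\cT=\Lambda^\times$. For $L=K$ the character group of $\wh A$ is free of rank one over $\Lambda$. Fix a generator, and write its logarithm as $\sum_{\sigma\in\Sg}\omega_\sigma^{-1}z_\sigma$. For general $L$, the trace from $L$ to $K$ then identifies $\Lambda$ with the character group, by
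\[
y\longmapsto t_y=\exp\Bigl(\sum_{\sigma\in\Sg_L}\sigma(y)\,\omega_{\sigma|K}^{-1}\,z_\sigma\Bigr).
\]
Put $\omega_L=\prod_{\sigma\in\Sg_L}\omega_{\sigma|K}=\omega_K^{[L:K]}$.

The coordinate ring of $\wh A$ is the ring $B=R[[\Lambda]]$ of measures on $\Lambda$. Choose a $\Z_p$-basis $e_1,\dots,e_n$ of $\Lambda$ and put $\delta=\det(\sigma(e_j))$. The module of top forms on $\wh A$ is $\wh\Omega=B\eta_0$, where
\[
\eta_0=\bigwedge_j\frac{dt_{e_j}}{t_{e_j}}=\delta\,\omega_L^{-1}\,dz,\qquad dz=\bigwedge_\sigma dz_\sigma .
\]
All groups act by push-forward. Thus $u\in\cT$ sends $t_y$ to $t_{y/u}$ and $\eta_0$ to $u^{-\Sg}\eta_0$. Let $M=R[[\cT]]$, with $u$ acting as multiplication by $[u^{-1}]$. The map
\[
q:\wh\Omega\to M,\qquad q(f\eta_0)=\delta\,y^{-\Sg}\,f|_{\cT},
\]
is $\cT$-equivariant and kills $\eta_0$.

Let $\cD=\prod_\sigma\partial/\partial z_\sigma$, so that $\cD t_y=\omega_L^{-1}y^\Sg t_y$. Orthogonality of characters gives
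\begin{equation}\label{E:moment}
\int_\cT y^{k\Sg}\,dq(g\,dz)=\omega_L^k\sum_\fq\frac{(-1)^{\#\fq}}{\N\fq}\sum_{x\in\wh A[\fq]}(\cD^{k-1}g)(x).
\end{equation}
Here $\fq$ runs over the squarefree products of primes above $\Sg_p$, and $\#\fq$ is the number of prime factors.

The group of elements of $L^\times$ that are units above $\Sg_p$ is the product of $\mu_L$ and a free abelian group $\Delta$, which we fix. An element $\alpha\in\Delta$ gives isomorphisms $A_\fa\to A_{\alpha\fa}$, so $\Delta$ acts on the tower.

Let $V$ be the ring of finite adeles of $L$ away from $\Sg_p$. The points of $V/\wh\fa$ are pairwise disjoint \'etale torsion sections of $A_\fa$. Let $\cS$ be the module of locally constant, compactly supported functions $V\to R$. There is an exact sequence of $R$-free $\Delta$-modules
\begin{equation}\label{E:S}
0\to\cS^0\to\cS\xrightarrow{\ \phi\mapsto\phi(0)\ }R\to0 .
\end{equation}
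An $\wh\fa$-invariant function $\phi\in\cS$ defines a cycle $\sum_x\phi(x)[x]$ on $A_\fa$, compatibly with pull-back in the tower.

\subsection{Construction of the class}
We compute sheaf cohomology by Godement resolutions, which are functorial at the level of complexes. Let $\wh\cK$ be the complex so obtained from $\wh\Omega$ on $\Spec B$. It is a resolution of $\wh\Omega$. Its subcomplex $\wh\cK_0$ of sections supported on the zero section has cohomology only in degree $n$.

The fundamental class of the zero section is a map $R\to H^n(\wh\cK_0)$, which is $B$-linear and $\cT$-equivariant. The composite $R[-n]\to\wh\cK_0\to\wh\cK$ therefore defines the \emph{Euler class}
\[
e\in H^n(\Lambda\rtimes\cT,\wh\Omega).
\]
Here $y\in\Lambda$ acts as multiplication by $t_y$, and all groups are regarded as discrete.

\begin{prop}\label{P:Eis}
There is a class
\[
\Eis\in\Ext^{n-1}_{R[\Delta]}(\cS^0,M)=H^{n-1}(\Delta,\Hom_R(\cS^0,M))
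\]
with the following properties.
\begin{enumerate}
\item[(i)] Its boundary for \eqref{E:S} is $\pm q(e)\in H^n(\Delta,M)$.
\item[(ii)] Let $\Gamma'\subset\Delta\cap\fo_L^\times$ be a subgroup. Let $\phi\in\cS^0\otimes\C_p$ be invariant under $\Gamma'$ and $\wh\fb$, with support $D\subset A_\fb$. If $\zeta\in H^{n-1}_{\Gamma'}\bigl((A_\fb\smallsetminus D)_{\C_p},\Omega^n\bigr)$ has residue $\phi$, then $\Eis(\phi)=\pm q(\zeta|_{\wh A})$ in $H^{n-1}(\Gamma',M\otimes\C_p)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cK=\varinjlim_\fa R\Gamma(A_\fa,\Omega^n)$, the limit being taken along pull-backs. It is a complex of $R[\Delta]$-modules, with $H^0(\cK)=R\eta_0$ and
\[
H^i(\cK)=\varinjlim_\fa\ \textstyle\bigwedge^iH^1(A_\fa,\cO)\otimes R\eta_0 .
\]
Choose $\pi\in\fo_K$ that is a unit at $\Sg_p$ and is divisible by $p$ at $\Sb_p$. The map $A_{\pi\fa}\to A_\fa$ is isomorphic to multiplication by $\pi$. The free $R$-module $H^1(A_\fa,\cO)$ has type $\Sb_L$, so $\pi$ acts on it by a multiple of $p$. Hence $H^i(\cK)$ is uniquely $p$-divisible for $i\geq1$. Since $M$ is $p$-adically complete, it follows that
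\begin{equation}\label{E:van}
R\Hom_{R[\Delta]}(\cK/R\eta_0,M)=0 .
\end{equation}

Let $C$ be the mapping fibre of the restriction map $\cK/R\eta_0\to\wh\cK/R\eta_0$. The map $q$ gives a morphism $\wh\cK/R\eta_0\to M$ in the derived category. By \eqref{E:van}, there is a unique morphism $\tilde q:C\to M[-1]$ whose composite with $(\wh\cK/R\eta_0)[-1]\to C$ is $q[-1]$.

Let $\cK_{\rm t}\subset\cK$ be the subcomplex of sections supported on finitely many of the torsion sections $V/\wh\fa$. Define $\cK_{\rm t}^0$ in the same way, using only non-zero sections. Both have cohomology only in degree $n$. The complex $\cK^0_{\rm t}$ restricts to zero on $\Spec B$, and $\cK^0_{\rm t}\to\cK_{\rm t}\to\wh\cK_0$ is a short exact sequence on $H^n$. Fundamental classes map \eqref{E:S} to this sequence. We obtain morphisms of triangles
\[
(\cS^0\to\cS\to R)[-n]\longrightarrow(\cK_{\rm t}^0\to\cK_{\rm t}\to\wh\cK_0)\longrightarrow(C\to\cK/R\eta_0\to\wh\cK/R\eta_0).
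\]
Define $\Eis$ as the composite $\cS^0[-n]\to C\to M[-1]$. Compatibility with the connecting maps gives (i).

For (ii), use in the same way the morphism from the triangle $\cK_{\rm t}^0\to\cK\to\cK/\cK_{\rm t}^0$ to the last triangle above. The complex $\cK/\cK^0_{\rm t}$ computes $\varinjlim R\Gamma(A_\fa\smallsetminus D,\Omega^n)$, and its connecting map is the residue.
\end{proof}

\subsection{The Euler class}
Let $e_0\in H^n(\cT,R)$ be the image of $q(e)$ under the total mass map $M\to R$.

\begin{prop}\label{P:Euler}
For $u_1,\dots,u_n\in\cT$ we have
\[
e_0(u_1\wedge\dots\wedge u_n)=\pm E_L\det(\log_p\sigma u_j).
\]
\end{prop}

\begin{proof}
The left side is alternating and multilinear with values in $R$. It is therefore $\Z_p$-multilinear on the principal units, and equals $\kappa\det(\log_p\sigma u_j)$ for some $\kappa\in\C_p$. We must compute $\kappa$.

The Koszul complex on the elements $t_{e_j}-1$ resolves $R$ over $B$, and also computes the cohomology of $\bigoplus\Z e_j$. In it the fundamental class is represented by $\pm\eta_0$. Thus $e\cap(e_1\wedge\dots\wedge e_n)=\pm\eta_0$. By the transfer formula,
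\begin{equation}\label{E:Kos}
e\cap(p^he_1\wedge\dots\wedge p^he_n)=\pm\prod_j\frac{t_{e_j}^{p^h}-1}{t_{e_j}-1}\,\eta_0 .
\end{equation}
This measure gives mass $\pm1$ to every coset of $p^h\Lambda$.

Let $h\geq2$, $\cT_h=1+p^h\Lambda$ and $G_h=p^h\Lambda\rtimes\cT_h$. The group $\Lambda\rtimes\cT$ acts on $\Lambda$ by affine maps, with $u$ acting as $u^{-1}$. For $a\in\Lambda$, the mass of $a+p^h\Lambda$ is a $G_h$-invariant map $\wh\Omega\to R/p^h$. It sends $e$ to a class $c_a\in H^n(G_h,R/p^h)$. Also
\[
\tau_a:G_h\to\Lambda/p^h,\qquad g\mapsto p^{-h}(g(a)-a),
\]
is a homomorphism. Let $d_a\in H^n(G_h,R/p^h)$ be the cup product of its $n$ coordinates. Put $b=1+p^2$ and $c=\prod_{i=1}^n(b^i-1)$. We claim that
\begin{equation}\label{E:claim}
c\,(c_a\mp d_a)=0,
\end{equation}
the sign being the one that makes $c_a\mp d_a$ vanish on $p^h\Lambda$ in \eqref{E:Kos}.

Conjugating by the translation by $a$ reduces us to $a=0$. Conjugation by the scalar $b\in\cT$ multiplies both $c_0$ and $d_0$ by $b^{-n}$. We have
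\[
H^j(p^h\Lambda,R/p^h)=\Hom(\textstyle\bigwedge^jp^h\Lambda,R/p^h).
\]
So this conjugation acts by $b^{-j}$ on the term $H^{n-j}(\cT_h,H^j(p^h\Lambda,R/p^h))$ of the Hochschild--Serre spectral sequence. By \eqref{E:Kos}, the class $c_0\mp d_0$ has no component with $j=n$. It is therefore killed by $\prod_{j<n}(b^{-n}-b^{-j})$, which proves \eqref{E:claim}.

Now take $u_j=1+p^he_j$. The image of $q(e)\cap(u_1\wedge\dots\wedge u_n)$ in $R[\cT/\cT_h]$ is invariant under $\cT$, because $\cT$ is abelian. So it gives the same mass $x_h$ to every coset. Apply \eqref{E:claim} with $a=1$. Since $\tau_1(u_j)=-e_j$, we get $c\,x_h\equiv\pm c\,\delta\pmod{p^h}$. Hence $x_h\to\pm\delta$ as $h\to\infty$.

The total mass is $[\cT:\cT_h]x_h=p^{nh}E_Lx_h$. On the other hand, $p^{-nh}\det(\log_p\sigma u_j)\to\delta$. Thus $\kappa=\pm E_L$.
\end{proof}

\subsection{The moments of the Eisenstein class}
Put $\Gamma=\Delta\cap\fo_L^\times$. Orient it and its subgroups of finite index by the map $u\mapsto(\log|\sigma u|)_\sigma$, with the last coordinate omitted. The homomorphism $u\mapsto u^\Sg$ has finite image on $\Gamma$. Let $\fo_{(\Sg)}$ be the ring of elements of $L$ that are integral above $\Sg_p$.

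\begin{prop}\label{P:moments}
Let $\Gamma'\subset\Gamma$ be a subgroup of finite index on which $u^\Sg=1$. Let $\phi\in\cS^0\otimes\C_p$ be $\Gamma'$-invariant, and let $k\geq4$. Then
\[
\int_\cT y^{k\Sg}\,d\bigl(\Eis(\phi)\cap[\Gamma']\bigr)
=\pm\,\omega_L^k\,(k-1)!^{\,n}\sum_\fq\frac{(-1)^{\#\fq}}{\N\fq}\sum_{v}\frac{\phi(v)}{v^{k\Sg}},
\]
where $v$ runs over the non-zero elements of $\fq^{-1}\fo_{(\Sg)}$ modulo $\Gamma'$.
\end{prop}

\begin{proof}
Choose an integer $a>1$ in $\Delta$. Applying $a$ to $\phi$ multiplies both sides by $a^{-nk}$. It acts on $H^i(\cK)\otimes\C_p$ by $a^{-n-i}$, and $nk>2n$. So we may replace $\phi$ by its image under $\prod_{i=0}^n([a]-a^{-n-i})$. This operator kills $H^*(\Gamma',\cK\otimes\C_p)$. Hence, for $\fb$ small enough, a class $\zeta$ as in Proposition \ref{P:Eis}(ii) exists. We trivialize $\Omega^n$ by $dz$ and regard $\zeta$ as an analytic class with values in $\cO$. By \eqref{E:moment}, it is enough to compute $\cD^{k-1}\zeta$.

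Let $X=\R_{>0}^n/\R_{>0}$, with $u\in\Gamma'$ acting by $x_\sigma\mapsto x_\sigma|\sigma u|^{-2}$. This action is free and cocompact. For a $\Gamma'$-stable open set $W\subset A_\fb(\C)$, the group $H^*_{\Gamma'}(W,\cO)$ is computed by the invariant smooth forms in $d\bar z_\sigma$ and $dx_\sigma$ on $W\times X$. The differential is $d'=\bar\partial+d_X$. Put
\[
\varrho_i=\frac{x_i|z_i|^2}{\sum_jx_j|z_j|^2},\qquad
\beta=\frac{(n-1)!}{z_1\cdots z_n}\sum_i(-1)^{i-1}\varrho_i\bigwedge_{j\ne i}d'\varrho_j .
\]
Both $\varrho_i$ and $d'\varrho_i$ are divisible by $z_i$, so $\beta$ is smooth on $(\C^n\smallsetminus0)\times X$. It is invariant, and it is closed because $\sum\varrho_i=1$. For fixed $x$ it is the Bochner--Martinelli form, whose residue is $\pm$ the fundamental class of the origin.

If no $z_i$ vanishes, then $x\mapsto(\varrho_i)$ maps $X$ diffeomorphically onto the open simplex. So $\int_X\beta=\pm z^{-\Sg}$. Since $z_j\,\partial\varrho_i/\partial z_j=\varrho_i(\delta_{ij}-\varrho_j)$, we may differentiate under the integral sign. We obtain
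\begin{equation}\label{E:BM}
\int_X(\cD^{k-1}\beta)(-v)=\pm(k-1)!^{\,n}\,v^{-k\Sg},
\end{equation}
and the integral of the absolute value is $O(|v^\Sg|^{-k})$.

The coefficients of $\beta$ are homogeneous of degree at most $-n$ in $(z,\bar z)$. Hence for $j\geq2$ the series
\[
\beta_j=\sum_{v\in\fo_{(\Sg)}}\phi(v)\,(\cD^j\beta)(z-v)
\]
converges locally uniformly, with all its derivatives. It is a closed invariant form on $(A_\fb(\C)\smallsetminus D)\times X$.

Cohomology with supports in $D$ is concentrated in degree $n$, so equivariant residues are detected at a fixed $x$. Thus $\cD^2\zeta$ and $\pm\beta_2$ have the same residue, and their difference comes from $H^{n-1}_{\Gamma'}(A_\fb(\C),\cO)$. This group is computed by translation-invariant forms, so $\cD$ kills it. Therefore $\cD^{k-1}\zeta=\pm\beta_{k-1}$ for $k\ge4$.

Finally, sum $\beta_{k-1}$ over $A_\fb[\fq]=\fq^{-1}\fb/\fb$. Since $\phi$ is $\wh\fb$-invariant, the result is $\sum\phi(v)(\cD^{k-1}\beta)(-v)$, with $v$ running over $\fq^{-1}\fo_{(\Sg)}$. Integrate over $X/\Gamma'$, unfold, and apply \eqref{E:BM}.
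\end{proof}

\section{The $p$-adic class number formula}\label{S:CNF}

\subsection{The $p$-adic $L$-function of $L$}
Let $S$ be admissible. Let $\cG_{L,S}$ be the Galois group of the maximal abelian extension of $L$ unramified outside $S\cup\Sg_p$, regarded as a quotient of $\cC_L$. Consider a character $\rho:\cG_{L,S}\to\cA^\times$ of one of two kinds:
\begin{itemize}
\item $\cA$ is an $R$-algebra in which $p$ is nilpotent, and $\rho$ has open kernel;
\item $\cA$ is a valuation ring finite over $R$, and $\rho$ is the avatar of a Hecke character of infinity type $k\Sg_L$.
\end{itemize}

For $w\nmid\Sg_p$, let $\cS_w$ be the module of locally constant, compactly supported functions $L_w\to\cA$. We let $L_w^\times$ act on it by
\[
(x\star f)(y)=\rho_w(x)^{-1}f(x^{-1}y).
\]
Let $\cS^0_w$ be the submodule of functions that vanish at $0$. Taking tensor products, we get an action of $\Delta$ on $\cS\otimes\cA$. Integration of $\rho|_\cT$ defines a $\Delta$-invariant pairing
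\[
\langle\ ,\ \rangle:\Hom_R(\cS^0,M)\times(\cS^0\otimes\cA)\to\cA .
\]
Following \cite{Sp,DS}, for $w\in S_L$ we use the cocycle
\[
z_w:L_w^\times\to\cS_w^0,\qquad z_w(x)=\rho_w^{-1}\cdot(1_{\fo_w}-1_{x\fo_w}).
\]

Let $J^S\subset J$ be the subgroup of ideals prime to $S$. The group $\Delta$ acts on it with $h_{L,S}$ orbits, and with stabilizer $\Gamma_S=\Delta\cap U_{L,S}$. By Shapiro's lemma, $H_{n+r}(\Delta,\Z[J^S])$ is a sum of $h_{L,S}$ copies of $H_{n+r}(\Gamma_S,\Z)$. Let $\vartheta_S$ be the sum of their positive generators. Push it forward along the equivariant map $\fa\mapsto\rho(\fa)^{-1}1_{\wh\fa}$ to $\bigotimes'_{w\notin S_L}\cS_w$, and put
\[
Z(\rho)=(z_{w_0}\cup\dots\cup z_{w_r})\cap\vartheta_S\in H_{n-1}(\Delta,\cS^0\otimes\cA),\qquad
\Theta_{L,S}(\rho)=\pm\langle\Eis,Z(\rho)\rangle .
\]
This is functorial in $(\cA,\rho)$, so it comes from a measure $\Theta_{L,S}\in R[[\cG_{L,S}]]$. Put $\theta_{L,S}=\Theta_{L,S}/|\mu_L|$. The sign in the definition is fixed by the next result.

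\begin{prop}\label{P:interp}
Let $\rho$ be the avatar of a Hecke character $\lambda$ of $L$ of infinity type $k\Sg_L$, with $k\ge4$ and $\lambda$ unramified outside $S_L$. Then
\[
\theta_{L,S}(\rho)=\omega_L^k\,(k-1)!^{\,n}\,E(\lambda)\,L_S(0,\lambda).
\]
\end{prop}

\begin{proof}
The cocycle $z_w$ comes, through $\ord_w$, from the generator of $H^1(\Z,\Z[\Z])$. The valuations identify $\Gamma_S/\Gamma$ with a subgroup of finite index in $\Z^{S_L}$. Capping its fundamental class with the product of these generators gives the sum of all its cosets. Hence $Z(\rho)$ is the image of $\pm\sum_\fa[\Gamma]\otimes\phi_\fa$, where $\fa\in J$ runs over the ideal classes of $L$ and
\[
\phi_\fa=\bigotimes_{w\in S_L}\rho_w^{-1}1_{a_w\fo_w^\times}\otimes\bigotimes_{w\notin S_L}\rho_w(a_w)^{-1}1_{a_w\fo_w}.
\]
Here $a_w$ generates $\fa$ at $w$, and $w\nmid\Sg_p$ throughout.

For $v\in L^\times$ in the support of $\phi_\fa$ we have $\phi_\fa(v)v^{-k\Sg}=\lambda(v\fa^{-1})$. Summing over $\fa$ and over $v\in\fq^{-1}\fo_{(\Sg)}$ modulo $\Gamma$ therefore gives $|\mu_L|\lambda(\fq)^{-1}L_S(0,\lambda)$. Now apply Proposition \ref{P:moments} and divide by $[\Gamma:\Gamma']$.
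\end{proof}

Fix $a\geq0$ such that $\ell=p^a\ell_\Sg$ and $\bar\ell=p^a\ell_{\Sb}$ take values in $\Z_p$.

\begin{lm}\label{L:Artin}
Let $\varphi$ be a continuous homomorphism from $\cC_K$ to a profinite abelian group $\Phi$, unramified outside $S$. Put $\nu=(1+T)^\ell[\varphi]$, with values in $R[[\Phi]][[T]]^\times$. Suppose that $H/K$ is unramified outside $S$.
\begin{enumerate}
\item[(a)] For $K\subset L\subset H$, we have $\theta_{L,S}(\nu\circ\N_{L/K})=\prod_{\xi\in\wh{\Gal(L/K)}}\theta_{K,S}(\xi\nu)$.
\item[(b)] For $v\notin S\cup\Sg_p$, we have $\theta_{K,S\cup\{v\}}(\xi\nu)=(1-\xi\nu(v))\,\theta_{K,S}(\xi\nu)$.
\item[(c)] If $S$ consists of $\Sb_p$ and the primes where $\chi$ ramifies, then for some $b\in\C_p$
\[
\cL_\Sg(s,t,\chi)=c_K\,e^{bs}\,\theta_{K,S}\bigl(\chi e^{s\ell_\Sg+t\ell_{\Sb}}\bigr).
\]
\end{enumerate}
\end{lm}

\begin{proof}
For $k$ sufficiently divisible, $e^{k\ell_\Sg}$ is the avatar of an unramified Hecke character of infinity type $k\Sg$. An element of $R[[\Phi]][[T]]$ is determined by its values at $1+T=e^{k/p^a}$, for such $k$, and at the characters of $\Phi$ of finite order. At these points, (a) and (b) follow from Proposition \ref{P:interp}.

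For (c), take $\varphi=\bar\ell$. By \eqref{E:Katz}, the values of $\cL_\Sg(\chi)$ and $c_K\theta_{K,S}$ at the same points differ by the factor $(\omega/\omega_K)^k$. They are non-zero, since the Euler product converges. So this factor is $p$-adically continuous in $k$. It follows that $\omega/\omega_K$ is a unit, and that the factor equals $e^{bk}$ with $b=\log_p(\omega/\omega_K)$ when $k$ is sufficiently divisible. For each such $k$, we get an identity of bounded measures on $\Phi$. The assertion follows by analyticity in $s$.
\end{proof}

\subsection{The leading term}

\begin{thm}\label{T:CNF}
Let $\rho:\cG_{L,S}\to\cA^\times$ be of the first kind, and let $I\subset\cA$ be an ideal.
\begin{enumerate}
\item[(i)] If $\rho_w\equiv1\pmod I$ for all $w$ in a proper subset $W\subsetneq S_L$, then $\Theta_{L,S}(\rho)\in I^{\#W}$.
\item[(ii)] If $\rho\equiv1\pmod I$, put $\psi=\rho-1:\cG_{L,S}\to I/I^2$. Then
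\[
\Theta_{L,S}(\rho)\equiv-h_{L,S}\,E_L\Reg_{L,S}(\psi)\pmod{I^{r+1}}.
\]
\end{enumerate}
\end{thm}

In (ii), the regulator is taken on a positive basis of $\Gamma_S$ and is expanded along its first $n$ columns. The minors that occur lie in $E_L^{-1}R$, by Proposition \ref{P:Euler}.

\begin{proof}
(i) Number the places so that $w_0\notin W$. For $w\in W$, the cocycle $z_w$ is cohomologous in $\cS_w$ to
\begin{align*}
z'_w(x)&=z_w(x)-(1-x)\star1_{\fo_w}\\
&=(\rho_w^{-1}-1)1_{\fo_w}-(\rho_w^{-1}-\rho_w(x)^{-1})1_{x\fo_w}.
\end{align*}
This function takes values in $I$, and its value at $0$ is $\rho_w(x)^{-1}-1$. The module $\cS^0_{w_0}\otimes\bigotimes'_{w\neq w_0}\cS_w$ is contained in $\cS^0\otimes\cA$. So we may replace $z_w$ by $z'_w$ in the definition of $Z(\rho)$. Then $Z(\rho)$ comes from a class with coefficients in $\cS^0\otimes I^{\#W}$.

(ii) Take $W=\{w_1,\dots,w_r\}$ and reduce the coefficients to $I^r/I^{r+1}$. The twist by $\rho$ disappears, and integration of $\rho|_\cT$ becomes the total mass. The cocycle $z_{w_0}$ becomes $(1-x)1_{\fo_{w_0}}$, which represents $\pm$ the class of the extension
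\[
0\to\cS_{w_0}^0\to\cS_{w_0}\to\cA\to0
\]
modulo $I$. Tensor this extension with the remaining $\cS_w$, and map the result to \eqref{E:S} by evaluation at $0$. By naturality of connecting maps, $Z(\rho)$ becomes $\pm\partial Z_0$, where $\partial$ is the connecting map of \eqref{E:S} and
\[
Z_0=h_{L,S}\,(\psi_{w_1}\cup\dots\cup\psi_{w_r})\cap[\Gamma_S]\in H_n(\Delta,I^r/I^{r+1}).
\]
Propositions \ref{P:Eis}(i) and \ref{P:Euler} now give
\[
\Theta_{L,S}(\rho)\equiv\pm\,e_0\cap Z_0=\pm\,h_{L,S}\,E_L\Reg_{L,S}(\psi).
\]

The sign depends only on $n$ and $r$. It is therefore enough to find, for each pair $(n,r)$, one example in which the asserted formula holds and is non-zero.

Take $F$ totally real and cyclic of degree $n$, an imaginary quadratic field $K_0$, and a large prime $p$ that is inert in $F$ and split in $K_0$. Let $L=K=FK_0$. Then $\#\Sb_p=1$, so there is an admissible set $S$ with $r+1$ elements. Let $R_p(F)$ and $R_p(K)$ be the determinants of $\log_p\sigma u_i$, with one $\sigma\in\Sg$ omitted, on bases of units whose archimedean determinants are positive. They are non-zero by Brumer's theorem \cite{Br}. By \cite[Proposition 4.8]{BH} and \cite{Co},
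\[
\lim_{s\to0}\frac{\cL_\Sg^*(s,\one)}{\zeta_{F,p}(1-s)}=\frac{h_K}{2^nh_F},\qquad
\lim_{s\to0}s\,\zeta_{F,p}(1-s)=-\frac{2^{n-1}h_FR_p(F)}{\sqrt{D_F}}\,E_K .
\]
With $Q=[\fo_K^\times:\mu_K\fo_F^\times]$, we have $R_p(F)=QR_p(K)$ and $[\fo_K^\times:\fo_F^\times]=Q|\mu_K|/2$. By Lemma \ref{L:Artin}(b),(c), the leading term of $\theta_{K,S}(e^{s\ell_\Sg})$ is then
\begin{equation}\label{E:test}
-\frac{h_K}{|\mu_K|}\,E_K\,R_p(K)\prod_{v\in S}(-\ell_\Sg(v))\cdot s^r .
\end{equation}
This is non-zero by Lemma \ref{L:reg}(c).

Now restore the column $w_0$ in $\Reg_{\ell_\Sg}$ and $\Reg_\infty$. In both matrices the columns then add up to zero, so we may omit a column $\sigma$ instead. The resulting matrices are block triangular. Writing $R_\infty(K)$ for the usual regulator, we get
\[
\frac{\Reg_{\ell_\Sg}}{\Reg_\infty}=\frac{R_p(K)}{R_\infty(K)}\prod_{v\in S}\frac{-\ell_\Sg(v)}{\log\N v}.
\]
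By \eqref{E:Dir}, the expression \eqref{E:test} equals $-h_{K,S}E_K\Reg_{K,S}(s\ell_\Sg)/|\mu_K|$, as required.
\end{proof}

\section{Auxiliary primes and applications to the Katz $p$-adic $L$-functions}\label{S:aux}

Fix an admissible set $S$ that contains the primes ramified in $H/K$, and whose decomposition groups generate $G=\Gal(H/K)$.

\subsection{A tamely ramified direction}
Let $\fX$ be the Galois group, written additively, of the maximal abelian pro-$p$ extension of $H$ unramified outside $\Sg_p$. For $w\nmid\Sg_p$ let $[w]\in\fX$ be the class of a uniformizer. Class field theory gives an exact sequence of $\Q_p[G]$-modules, which defines $\cN$:
\[
0\to\cN\to\Q_p\otimes\fo_H^\times\xrightarrow{\ \log\ }\prod_{\fP\mid\Sg_p}H_\fP\xrightarrow{\ \rec\ }\Q_p\otimes\fX\to0 .
\]
For every $u\in H^\times$ that is a unit above $\Sg_p$, we also have
\begin{equation}\label{E:rec}
\rec(\log u)+\sum_w\ord_w(u)[w]=0 .
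\end{equation}

Both $\prod H_\fP$ and $(\Q_p\otimes\fo_H^\times)\oplus\Q_p$ are isomorphic to $\Q_p[G]^d$. The map $\ell_H=\ell\circ\N_{H/K}$ is a non-zero $G$-invariant form on $\fX$. So $\cN$ is isomorphic to the kernel of $\ell_H$ on $\Q_p\otimes\fX$. Choose a $G$-equivariant map $f$ from $\Q_p\otimes\fo_H^\times$ to this kernel that is injective on $\cN$. Expanding $f$ as a tensor, averaging over $G$ and rescaling, we may write
\[
f(u)=\sum_{j=1}^b\sum_{g\in G}\kappa_j(g^{-1}u)\,g x_j,
\]
with $\kappa_j\in\Hom(\fo_H^\times,\Z_p)$, $x_j\in\fX$ and $\ell_H(x_j)=0$. If $\cN=0$, we may take $b=0$. Choose also $\gamma\in\fX$ with $\ell_H(\gamma)\ne0$.

\begin{lm}\label{L:Cheb}
After multiplying the $\kappa_j$, the $x_j$ and $\gamma$ by a fixed power of $p$, the following holds for every $m$. There are primes $w_j,w_j'$ of $H$, for $1\le j\le b$, and a homomorphism $\varphi_m:\cC_K\to\Z/p^m$, such that:
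\begin{enumerate}
\item[(a)] the primes of $K$ below them form a set $Q_m$ of $2b$ primes, disjoint from $S\cup\Sg_p$ and split completely in $H$;
\item[(b)] $[w_j]\equiv\gamma+x_j$ and $[w'_j]\equiv\gamma$ modulo $p^m\fX$;
\item[(c)] $\varphi_m$ is unramified outside $Q_m$, and for $u\in\fo_H^\times$,
\[
\varphi_{m,w_j}(u)=h_K\kappa_j(u),\qquad\varphi_{m,w'_j}(u)=-h_K\kappa_j(u).
\]
\end{enumerate}
\end{lm}

\begin{proof}
Put $H_\infty=H(\mu_{p^\infty})$ and consider the map
\[
\Gal(\overline H/H_\infty)\longrightarrow\Hom(\fo_H^\times,\Z_p(1))\times\fX .
\]
Its first component has open image by Kummer theory, since the groups $H^1(H_\infty/H,\mu_{p^m})$ have bounded exponent. Its second component has open image, since the inertia groups above $\Sb_p$ are open in $\Gal(H_\infty/H)$. The image is stable under $\Gal(H_\infty/H)$, which acts by the cyclotomic character on the first factor and trivially on the second. So the image is open in the product.

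Fix a generator of $\Z_p(1)$. After rescaling, the image contains all the pairs $(\kappa_j,\gamma+x_j)$ and $(\kappa_j,\gamma)$. The Chebotarev theorem gives primes $w_j,w_j'$ of degree one that satisfy (a) and (b). Their $p^m$-th power residue symbols give homomorphisms $l_j,l_j'$ from the multiplicative groups of the residue fields to $\Z/p^m$, both equal to $\kappa_j$ on $\fo_H^\times$.

Regard $\sum_j(l_j-l_j')$ as a homomorphism on the unit ideles of $K$. It vanishes on $\fo_K^\times$, so it is defined on a subgroup of index $h_K$ in $\cC_K$. Let $\varphi_m$ be its composite with the $h_K$-th power map.
\end{proof}

Put $S_m=S\cup Q_m$. For each of the $2b$ primes $w$ just chosen, let $\pi_w$ be a generator of $w^{h_H}$. The conjugates of these elements and $U_{H,S}$ generate a subgroup of $U_{H,S_m}$ of bounded index. We identify this subgroup with the fixed $G$-module
\[
U=U_{H,S}\oplus\Z[G]^{2b}.
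\]
Likewise we identify $Y_{S_m}$ with $Y=Y_S\oplus\C_p[G]^{2b}$. Consider the map $\lambda_{\psi_m}$ on $U$, where
\[
\psi_m=T_1\ell+T_2\bar\ell+T_3\varphi_m .
\]
Its coefficients lie in fixed compact sets, those involving $\varphi_m$ being defined modulo $p^m$. From now on we let $m\to\infty$ along a subsequence for which they converge. The limit is a $G$-equivariant map
\[
\lambda_*:\C_p\otimes U\to Y\otimes\C_p[T_1,T_2,T_3].
\]
Its image is killed by the form $p^aT_1\sum_\sigma y_\sigma+\sum_wy_w$. We extend $\lambda_*$ to the vector $\mathbf e$ as in \S\ref{S:reg}, with $\lambda_*(\mathbf e)$ supported on $S_H$.

\begin{lm}\label{L:nondeg}
The map $\lambda_*$ is invertible over $\C_p(T_1,T_2,T_3)$.
\end{lm}

\begin{proof}
The linear form above does not vanish on $\lambda_*(\mathbf e)$. So it suffices to prove injectivity on $U$, and we may specialize to $(T_1,T_2,T_3)=(1,0,\epsilon)$.

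Suppose that $u_0+\epsilon u_1+\cdots\in U\otimes\C_p[[\epsilon]]$ is in the kernel, with $u_0\ne0$. Below, $\log$, $[w]$ and $\varphi_w$ denote the limits of the corresponding objects. We have $\log u_0=\log u_1=0$, and at each finite coordinate $w$,
\[
\ell_H([w])\ord_w(u_0)=0,\qquad \ell_H([w])\ord_w(u_1)+\varphi_w(u_0)=0 .
\]
Here $\ell_H([w])\ne0$: for $w\in S_H$ this is Lemma \ref{L:reg}(c), and for the auxiliary places it equals $\ell_H(\gamma)$. Hence $u_0\in\C_p\otimes\cN$.

The relation \eqref{E:rec} passes to the limit. Applying it to $u_1$ and using Lemma \ref{L:Cheb}, we get
\[
0=\sum_w\frac{\varphi_w(u_0)}{\ell_H([w])}\,[w]
=\frac{h_K}{\ell_H(\gamma)}\sum_{j,g}\kappa_j(g^{-1}u_0)\,\bigl(g(\gamma+x_j)-g\gamma\bigr)
=\frac{h_K}{\ell_H(\gamma)}f(u_0).
\]
This contradicts the injectivity of $f$ on $\cN$.
\end{proof}

\subsection{Proof of Theorem \ref{TA}}
Put $\nu=(1+T_1)^\ell(1+T_2)^{\bar\ell}$ and $\psi=T_1\ell+T_2\bar\ell$. Every character $\xi\ne\one$ of $G$ is non-trivial at some place of $S$. Apply Theorem \ref{T:CNF}(i) to $K$, modulo arbitrarily high powers of $(p,T_1,T_2)$. It shows that
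\[
\Theta_{K,S}(\xi\nu)\in(T_1,T_2)^{r_S(\xi)}\quad\text{for all }\xi\in\wh G .
\]
Let $P_\xi$ be the part of $\theta_{K,S}(\xi\nu)$ of degree $r_S(\xi)$.

Substitute $s=p^a\log(1+T_1)$ and $t=p^a\log(1+T_2)$. By Lemma \ref{L:Artin}(b),(c), the series $c_K\theta_{K,S}(\chi\nu)$ equals $\cL_\Sg(s,t,\chi)$ times a unit with constant term $1$, times the Euler factors at $S\smallsetminus\Sb_p$. The leading terms of these Euler factors are non-zero, and they are the factors that occur in Lemma \ref{L:reg}(b). This proves the first assertion of the theorem. It also reduces the second to the identity
\begin{equation}\label{E:goal}
\prod_{\xi\sim\chi}P_\xi=\prod_{\xi\sim\chi}\sP_S(\xi,\psi).
\end{equation}

Let $\lambda_0$ be the $G$-equivariant isomorphism onto $Y$ that agrees with $\lambda_\infty$ on $U_{H,S}$ and on $\mathbf e$, and sends $\pi_w$ to $-h_H$ times the basis vector at $w$. Define
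\[
\sP_*(\xi)=E(\xi)L^*_S(0,\xi)\det\bigl(\lambda_*\lambda_0^{-1}\mid Y[\xi]\bigr)\in\C_p[T_1,T_2,T_3].
\]
By Lemma \ref{L:nondeg}, this polynomial is non-zero for every $\xi\in\wh G$.

Put $I=(T_1,T_2,T_3)$ and fix $N>\#S_{m,H}$. There is a constant $c$, independent of $m$, such that $\nu_m=\nu\cdot(1+T_3)^{\varphi_m}$ is well defined with values in $R[T_1,T_2,T_3]/(p^{m-c},I^N)$. By Theorem \ref{T:CNF}(i), $\Theta_{K,S_m}(\xi\nu_m)$ lies in $I^{r_{S_m}(\xi)}$. Lift its part of degree $r_{S_m}(\xi)$ to a form over $R$, divide by $|\mu_K|$, and call the result $P_{\xi,m}$. These forms have bounded coefficients. We claim that for $K\subset L\subset H$,
\begin{equation}\label{E:limit}
\lim_{m\to\infty}\ \prod_{\xi\in\wh{\Gal(L/K)}}P_{\xi,m}=\prod_{\xi\in\wh{\Gal(L/K)}}\sP_*(\xi).
\end{equation}

The degrees $r_{S_m}(\xi)$ add up to $\#S_{m,L}-1$. By Lemma \ref{L:Artin}(a) and Theorem \ref{T:CNF}(ii), the product on the left is congruent modulo $p^{m-O(1)}$ to
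\[
-\frac{h_{L,S_m}}{|\mu_L|}\,E_L\Reg_{L,S_m}(\psi_m\circ\N_{L/K}).
\]
Compute this by \eqref{E:Dir}, on a fixed basis of $U^{\Gal(H/L)}$ modulo torsion. That basis generates a subgroup of bounded index in $U_{L,S_m}$, so this changes the modulus only by a bounded power of $p$.

On this basis the archimedean matrix is block triangular. The auxiliary places contribute the same product of the numbers $\log\N v$ to its determinant and to $\zeta^*_{L,S_m}(0)$. After cancelling these, we are left with $\zeta_{L,S}^*(0)$ and the determinant of $\lambda_0$, which do not depend on $m$. The $p$-adic matrix converges to that of $\lambda_*$. The argument of Lemma \ref{L:reg}(a) now gives \eqref{E:limit}.

The Gauss norm is multiplicative, so it extends to an absolute value on $\C_p(T_1,T_2,T_3)$. The limits in \eqref{E:limit} are non-zero, so we may divide these relations by one another. The group $G$ is cyclic, and its faithful characters are the $\xi\sim\chi$. M\"obius inversion over the intermediate fields therefore gives
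\[
\lim_{m\to\infty}\prod_{\xi\sim\chi}P_{\xi,m}=\prod_{\xi\sim\chi}\sP_*(\xi).
\]

Finally put $T_3=0$, and let $\Pi=\lim_m\prod_{v\in Q_m}(-\psi(v))$. This is a non-zero polynomial, because the coefficient of $T_1$ in each $\psi(v)$ tends to $\ell_H(\gamma)$. By Lemma \ref{L:Artin}(b), $P_{\xi,m}|_{T_3=0}$ tends to $\Pi\cdot P_\xi$. The map $\lambda_*|_{T_3=0}$ is block triangular, so $\sP_*(\xi)|_{T_3=0}=\Pi\cdot\sP_S(\xi,\psi)$. Cancelling the powers of $\Pi$ gives \eqref{E:goal}.\qed

\subsection{Proof of Theorem \ref{TB}}
By Lemma \ref{L:reg}(c), the product of Euler factors in the definition of $\cL^*_\Sg(s,\chi)$ vanishes to order exactly $r(\chi)$. So $\cL_\Sg^*(s,\chi)$ is analytic at $0$ by Theorem \ref{TA}. The first identity follows from Theorem \ref{TA} with $t=0$ and from \eqref{E:line}. The second follows from the first, Theorem \ref{TA} with $s=t=1$, and \eqref{E:diag}.\qed

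\appendix
\section{Transcendence and the non-vanishing of the regulators}

We prove Theorem \ref{TC}. Its first assertion follows from Theorem \ref{TA}, since $E(\chi')L^*_{\Sb_p}(0,\chi')\ne0$.

Let $u_i$ be a basis of the $\Sb_p$-units of $H$ modulo torsion. Let $l$ be a homomorphism from $\overline\Q^\times/p^{\Z}$ to a field of characteristic zero. Consider the matrix $\mathbf M(l)$ with the following columns:
\[
\bigl(l(\sigma u_i)\bigr)_i\quad\text{for }\sigma\in\Sg_H,\qquad
\Bigl(\sum_{\tau\mid w}l(\tau u_i)\Bigr)_i\quad\text{for }w\mid\Sb_p .
\]
Here $\tau$ runs over the embeddings that induce $w$. The columns add up to zero, and there is one more column than there are rows. By Lemma \ref{L:reg}(a), the rows of $\mathbf M(\log_p)$ are independent if and only if $\sR(\xi;1,1)\ne0$ for all $\xi\in\wh G$.

The complex conjugate $\bar\tau$ of each $\tau\mid w$ lies in $\Sg_H$. So we do not change the rank if we replace column $w$ by
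\begin{equation}\label{E:col}
\Bigl(\sum_{\tau\mid w}\bigl(l(\tau u_i)-l(\bar\tau u_i)\bigr)\Bigr)_i .
\end{equation}

\subsection{The case of a CM field}
Suppose that $H$ is a CM field, and take $l=\log_p$. Then \eqref{E:col} is $\log_p\N_{H_w/\Q_p}(u_i/\bar u_i)$, which vanishes on units. The matrix is now block triangular. One block is the Leopoldt matrix of the maximal real subfield. The other is the square matrix whose determinant is, up to a non-zero factor, the Gross regulator of $H$ \cite{Gr}. If both blocks have independent rows, then so does $\mathbf M(\log_p)$.

Conversely, suppose that the rows of $\mathbf M(\log_p)$ are independent. Then so are the unit rows, and they span the hyperplane $\sum_\sigma y_\sigma=0$. Any combination of rows that vanishes in the columns \eqref{E:col} lies in this hyperplane, because the original columns add up to zero. So the Gross block is invertible.

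For $H=K$ this proves (ii). If $H/\Q$ is abelian, both blocks have independent rows by \cite{Br} and \cite[\S2]{Gr}. This proves (i).

\subsection{The general case}
Let $W$ be the $\Q$-vector space spanned by the conjugates of the $u_i$, modulo $p^\Q$. The map $\log_p$ is injective on $W$. A maximal minor of $\mathbf M(l)$ is a polynomial with rational coefficients in the values of $l$ on a basis of $W$. Under the hypothesis of (iii), this minor is non-zero for $l=\log_p$ as soon as it is non-zero for some $l$.

Take $l(x)=\log|x|-\ord_p(x)\log p$. Then column $\sigma$ is $(\log|\sigma u_i|)_i$, and \eqref{E:col} is $(\log|u_i|_w)_i$. The rows are independent by Dirichlet's unit theorem. This proves (iii).\qed

\end{document}
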